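\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.85cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[The mixed Littlewood problem with arbitrary shifts]{The mixed
Littlewood problem with arbitrary shifts, outside a set of dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\D$ be a pseudo-absolute value sequence whose ratios grow at most
polynomially, for instance the powers of a prime. We prove that there is a
set of packing dimension zero outside which every real $\beta$ satisfies
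\[
\liminf_{q\to\infty}\, q(\log q)^{\lambda}\abs{q-\kappa}_\D\norm{q\beta-\delta}=0
\]
for all $\lambda<1$, all real $\delta$ and all $\D$-adic $\kappa$. For
$\lambda>1$ this is known to fail on a set of full dimension, even without
shifts. The proof combines a Furstenberg set estimate with an inequality for
the mutual information between distant digits of $\beta$.
\end{abstract}

\maketitle

\section{Introduction}

Littlewood's conjecture predicts that
$\liminf_{q\to\infty} q\norm{q\alpha}\norm{q\beta}=0$ for all real $\alpha$
and $\beta$. Here $\norm{x}$ is the distance from $x$ to $\Z$. De Mathan and
Teuli\'e \cite{dMT} proposed a variant in which one of the two approximations
is replaced by divisibility. Let $\D=(n_k)_{k\ge0}$ be a \emph{pseudo-absolute
value sequence}, that is, a strictly increasing sequence of integers which
starts at $1$ and in which each term divides the next. Put
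$\abs{q}_\D=\inf\{1/n_k: n_k\mid q\}$. Their mixed Littlewood conjecture is
that
\begin{equation}\label{eq:mixed}
\liminf_{q\to\infty} q\abs{q}_\D\norm{q\beta}=0
\end{equation}
for every real $\beta$. The choice $n_k=p^k$ gives the $p$-adic Littlewood
conjecture.

Two kinds of metrical result go beyond Lebesgue measure in this problem. The
first comes from measure rigidity. Following the work of Einsiedler, Katok
and Lindenstrauss \cite{EKL} on Littlewood's conjecture, Einsiedler and
Kleinbock \cite{EK} showed that the exceptions to the $p$-adic conjecture
form a set of Hausdorff dimension zero. Their theorem is homogeneous and gives
no rate in \eqref{eq:mixed}.

The second kind gives a rate and allows a shift, but says much less about the
exceptions. Haynes, Jensen and Kristensen \cite{HJK} showed that if
$n_k\le C^k$, then there is a set of badly approximable $\beta$ of Hausdorff
dimension $1$ for which
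\begin{equation}\label{eq:hjk}
q\abs{q}_\D\norm{q\beta-\delta}<(\log q)^{-\lambda}
\end{equation}
has infinitely many solutions for every $\delta\in\R$, provided that
$\lambda<1/2$. The requirement that one $\beta$ should serve for all shifts
goes back to a problem of Cassels, solved by Shapira \cite{Sha}. The
estimates for lacunary sequences behind \eqref{eq:hjk} were sharpened by
Technau and Zafeiropoulos \cite{TZ}, and then by Chow and Technau \cite{CT},
whose bound gives every $\lambda<1$. See \cite{St,HSSZ} for further
refinements. These arguments use only the denominators $q=n_k$, and they apply
to typical points for a measure with Fourier decay. They cannot make the
exceptional set small in dimension, because $(n_k\beta)$ fails to be dense
modulo $1$ for a set of $\beta$ of dimension $1$.

One may also shift the second factor. For $\kappa$ in
$\Z_\D=\varprojlim\Z/n_k\Z$, put
\[
\abs{q-\kappa}_\D=\inf\{1/n_k: q\equiv\kappa \bmod n_k\}.
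\]
Inhomogeneous forms of the $p$-adic problem are studied in recent papers of
Aka, Gorodnik, Vishe and Yifrach \cite{AGVY} and of Chow and Jones \cite{CJ}.

Our main result has the exceptional set of the first kind of theorem and the
rate of the second, and it is uniform in both shifts.

\begin{thm}\label{thm:main}
Let $\D=(n_k)$ be a pseudo-absolute value sequence with
$n_k/n_{k-1}\ll k^C$ for some $C$. There is a set $E\subseteq\R$ of packing
dimension zero, and hence of Hausdorff dimension zero, with the following
property. If $\beta\notin E$, then for every $\lambda<1$, every $\delta\in\R$
and every $\kappa\in\Z_\D$ the inequality
\begin{equation}\label{eq:main}
q\abs{q-\kappa}_\D\norm{q\beta-\delta}<(\log q)^{-\lambda}
\end{equation}
holds for infinitely many $q\in\N$.
\end{thm}

The hypothesis covers all sequences with bounded ratios, as well as the
factorials and the primorials. A single set $E$ serves for any countable
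family of such sequences. In particular, Fourier decay is not needed for
results such as \eqref{eq:hjk}.

\begin{cor}
Let $\D$ be as in Theorem \ref{thm:main}, and let $\mu$ be a Borel measure on
$\R$ which vanishes on sets of Hausdorff dimension zero. Then the conclusion
of Theorem \ref{thm:main} holds for $\mu$-almost every $\beta$.
\end{cor}

This applies to Lebesgue measure and to Kaufman's measures, and equally to
the natural measure on the middle third Cantor set with $n_k=3^k$.

Badziahin and Velani \cite{BV} proved that
$\liminf q\log q\log\log q\,\abs{q}_\D\norm{q\beta}>0$ on a set of Hausdorff
dimension $1$. So the bound $1$ for $\lambda$ cannot be increased, and we
obtain the following dichotomy.

\begin{cor}
Let $\D$ be as in Theorem \ref{thm:main}. The set of $\beta$ for which
\eqref{eq:main} has only finitely many solutions for some $\delta$ and
$\kappa$ has Hausdorff dimension $0$ if $\lambda<1$, and $1$ if $\lambda>1$.
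The same holds if we insist that $\delta=\kappa=0$.
\end{cor}

Here is the idea of the proof. Choose $\beta$ at random from an exceptional
set of positive dimension, and look at its expansion in the mixed base $\D$
to precision $e^{-K}$. Take two short blocks of digits which are far apart.
Given the digits between them, their mutual information is typically at most
$K^{-1+o(1)}$. On the other hand, if the two blocks were independent, they
would produce a solution of $q\abs{q-\kappa}_\D\norm{q\beta-\delta}\ll\varepsilon$
with probability about $\varepsilon$. These two facts are incompatible when
$\varepsilon=K^{-\lambda}$.

Several ingredients have precedents. The use of distant digits as a source of
randomness goes back to Host \cite{Host}; see also \cite{BLMV,HS}. The bound
for the mutual information is a telescoping argument, akin to Tao's entropy
decrement \cite{Tao}. Raising the dimension of a measure by sum-product or
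projection estimates is the strategy of Bourgain, Furman, Lindenstrauss and
Mozes \cite{BFLM}. Closest to our setting is its use for random walks on the
space of lattices by B\'enard and He \cite{BH} and by B\'enard, He and Zhang
\cite{BHZ}. We have no fixed random walk, and we use the Furstenberg set
estimate of Orponen and Shmerkin \cite{OS} in its place.

Section \ref{sec:grids} sets up the language of grids and entropy and states
the result on independent blocks. Section \ref{sec:proofs} contains the
proofs, and Section \ref{sec:remarks} lists what remains open. The symbols
$\ll$ and $\asymp$ have their usual meaning. We write $\abs{\cdot}$ for the
norm of a vector or matrix, and $x\wedge x'$ for the determinant of two
vectors in $\R^2$.

\section{Grids and entropy}\label{sec:grids}

A \emph{grid} is a set $\Gamma=g(\Z^2+b)$ with $g\in\SL_2(\R)$ and
$b\in\R^2$. Its \emph{depth} $\Delta(\Gamma)$ is the least $\Delta\ge0$ such
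that all non-zero vectors of $g\Z^2$ have length at least $e^{-\Delta}$. We
can always choose $\abs{g}\ll e^{\Delta(\Gamma)}$ and $b\in[0,1)^2$. Put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
U(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},
\]
so that $a_tU(y)=U(e^ty)a_t$.

We work along sequences. Every object depends on a suppressed index. This
includes a finite probability space and a \emph{scale} $L\to\infty$. The
notation $o(\cdot)$ refers to this index and is uniform over the space, and we
pass to subsequences freely. Random variables take at most $\exp(L^{O(1)})$
values. With $H$ and $I$ denoting Shannon entropy and mutual information, we
put
\[
h(X\mid Y)=\lim H(X\mid Y)/L .
\]
We say that $Y$ \emph{determines} $X$ if each value of $Y$ is compatible with
at most $e^{o(L)}$ values of $X$. Then $h(X\mid Y)=0$. For a point $x$ of a
Euclidean space, $[x]_r$ is the dyadic cube containing $x$ whose side lies in
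$(e^{-rL}/2,e^{-rL}]$.

Call $X$ \emph{flat} if the number of its values, multiplied by the largest
probability of a value, is $e^{o(L)}$. These two quantities are then
$e^{H(X)+o(L)}$ and $e^{-H(X)+o(L)}$. Call an event \emph{large} if its
probability is at least $\exp(-L^{1/2+o(1)})$. We use three simple facts.
\begin{enumerate}
\item[(F1)] Conditioning on an event of probability $e^{-o(L)}$ keeps a flat
variable flat, and changes its entropy by $o(L)$.
\item[(F2)] Countably many variables can be made flat by conditioning on one
large event.
\item[(F3)] If $X$ and $(X,Y)$ are flat, then for all values $x$ outside a
set of probability $o(1)$, the law of $Y$ given $X=x$ is flat and has entropy
$H(Y\mid X)+o(L)$.
\end{enumerate}
The first is immediate, and the third follows from Markov's inequality. For
the second, take the first $J$ variables, where $J\to\infty$ slowly. After
discarding values of small total probability, the values of each variable
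fall into $L^{O(1)}$ classes on which the probability is constant up to a
factor $2$. Condition on the most likely combination of classes.

\emph{Whenever we introduce variables, we apply} (F2) \emph{to all finite
tuples formed from them and from the earlier variables}, unless we say
otherwise. By (F1), this changes no value of $h$ found earlier. Our variables
depend on real parameters, and changing a parameter by $\zeta$ leaves
$e^{O(\zeta L)+o(L)}$ possibilities for the new value. So it is enough to
treat rational parameters. Flatness and the limits $h$ then hold for all
parameters, locally uniformly.

A \emph{process} is a family of variables $X(s,t)$, $s\le t$, such that
$X(s,t)$ takes at most $e^{O((t-s)L)+o(L)}$ values, and such that $X(s,t')$
and the pair $(X(s,t),X(t,t'))$ determine each other whenever $s\le t\le t'$.
For any variable $Y$, the function $\rho(s,t)=h(X(s,t)\mid Y)$ is a Lipschitz
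pseudometric. By Kirchheim's theorem \cite[Theorem 2]{Kir}, for almost every
$t_0$ there is a number $d(t_0)$ with
\begin{equation}\label{eq:rate}
\rho(s,t)=d(t_0)(t-s)+o(\abs{s-t_0}+\abs{t-t_0})\qquad\text{as } s,t\to t_0 .
\end{equation}
We call such a $t_0$ \emph{regular}, and $d(t_0)$ the \emph{rate} of $X$
given $Y$. The sum of $\rho$ over the intervals of a partition of $[0,1]$
tends to $\int_0^1d$ as the mesh tends to zero \cite[Section 4.1]{AT}. In
particular $\rho(0,1)\le\int_0^1d$.

Now let $\Gamma$ be a random grid and $y$ a random point of $[0,1)$, each
taking $e^{O(L)}$ values. Write
\[
\Gamma_t=a_{tL}U(y)\Gamma=g_t(\Z^2+b_t),\qquad b_t\in[0,1)^2 .
\]
We call $(\Gamma,y)$ \emph{admissible} if there are constants $\sigma,c>0$
such that for all $r,t\in[0,1]$,
\begin{enumerate}[(i)]
\item $\Delta(\Gamma_t)=o(L)$ uniformly in $t$, and $g_t$ is chosen with
$\abs{g_t}=e^{o(L)}$;
\item $I(\Gamma;y)=o(L)$ and $h([y]_r)=\sigma r$;
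\item $h([g_t]_r\mid y)\ge cr$.
\end{enumerate}
The itinerary of the orbit is recorded by the matrices
\[
\gamma(s,t)=g_t^{-1}a_{(t-s)L}\,g_s\in\SL_2(\Z),
\]
which form a process, as we check below. The heart of the paper is the
following result.

\begin{thm}\label{thm:key}
Let $(\Gamma,y)$ be admissible.
\begin{enumerate}[(a)]
\item The rate of $\gamma$ given $y$ equals $1$ almost everywhere on $[0,1]$.
\item Suppose that the law of $(\Gamma,y)$ is obtained from a product measure
$\PP$ by conditioning on a large event. Let $0<\varepsilon\le1$ with
$\log(1/\varepsilon)=o(L)$. Then, along a subsequence, the $\PP$-probability
that $U(y)\Gamma$ contains a point $x$ with
\[
1\le x_2\le e^{L},\qquad \abs{x_1x_2}\le\varepsilon
\]
is at least $\varepsilon\exp(-L^{1/2+o(1)})$.
\end{enumerate}
\end{thm}

\section{Proofs}\label{sec:proofs}

We begin with three lemmas, then prove Theorem \ref{thm:key}, and end with
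Theorem \ref{thm:main}. The one deep result that we quote is the following.

A non-empty family of dyadic $\varrho$-squares is a \emph{$(\varrho,s,C)$-set}
if every dyadic square of side $r\in[\varrho,1]$ contains at most a proportion
$Cr^s$ of the family. A \emph{dyadic $\varrho$-tube} is the union of the lines
whose slope and intercept lie in a given dyadic $\varrho$-square of
$[-1,1)\times\R$. We identify the tube with that square.

\begin{thm}[Orponen and Shmerkin {\cite[Theorem 1.3]{OS}}]\label{thm:OS}
For $0<s<1$ and $s<t\le2$ there is $\eta>0$ such that the following holds for
all small dyadic $\varrho$. Let $\mathcal P$ be a
$(\varrho,t,\varrho^{-\eta})$-set of squares in $[0,1)^2$. Let $\mathcal T$ be
a family of dyadic $\varrho$-tubes which contains, for each $p\in\mathcal P$,
a $(\varrho,s,\varrho^{-\eta})$-set of tubes meeting $p$. Then
$\#\mathcal T\ge\varrho^{-2s-\eta}$.
\end{thm}

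\begin{lem}\label{lem:inc}
Let $v,w$ be random vectors of norm $e^{o(L)}$ with $v\wedge w=1$, and let $Y$
be a random variable. Assume that all tuples formed from $Y$, $[v]_r$ and
$[w]_{r'}$ are flat. Let $R>0$, $0<s<1$ and $s<t\le2$. If
\[
h([v]_r\mid Y)\ge tr\quad\text{and}\quad h([w]_r\mid Y,[v]_R)\ge sr
\qquad(0\le r\le R),
\]
then $h([w]_R\mid Y)>2sR$.
\end{lem}

\begin{proof}
By (F3) we may fix a typical value of $Y$. Condition on an event of
probability $e^{-o(L)}$, and apply a fixed element of $\SL_2(\R)$ of norm
$e^{o(L)}$, so that $v$ and $w$ lie within $1/10$ of $(1,0)$ and $(0,1)$. This
changes no value of $h$. The point $(v_2,v_1)$ lies on the line with slope
$w_1/w_2$ and intercept $1/w_2$, and these are bi-Lipschitz coordinates for
$w$. A translation moves the points into $[0,1)^2$.

Let $\varrho\asymp e^{-RL}$. By flatness, the law of $v$ gives mass at most
$\varrho^{-o(1)}r^t$ to each ball of radius $r\ge\varrho$. By (F3), for all
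values of $[v]_R$ outside a set of probability $o(1)$, the conditional law of
$w$ gives mass at most $\varrho^{-o(1)}r^s$ to each such ball. Discard the
other values. For each of these measures, sort the $\varrho$-squares
dyadically by mass and keep the heaviest class. This gives the sets required
in Theorem \ref{thm:OS}. So $[w]_R$ takes $\gg\varrho^{-2s-\eta}$ values, and
the lemma follows by flatness.
\end{proof}

The next lemma lets us zoom in on a process until it looks like a sequence of
independent blocks. A \emph{forward state} for a process $X$ is a family of
variables $S_t$, with $h(S_t)$ bounded, such that $(S_s,X(s,t))$ determines
$S_t$ for $s\le t$. A \emph{backward state} is defined by reversing time.

\begin{lem}\label{lem:zoom}
Let $t_0\in(0,1)$ be regular for $X$ given $Y$, with rate $d$. Replace the
scale $L$ by $T=\theta L$, where $\theta\to0$ sufficiently slowly, and measure
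time in units of $T$ from the origin $t_0L$. Then
\[
h(X(s,t)\mid Y)=d(t-s)\qquad\text{for all real } s\le t .
\]
If $S_t$ is a forward state at the new scale, then after moving the origin by
$o(L)$ we also have
\[
h\bigl(X(t,t')\mid Y,S_t,X(s,t)\bigr)=d(t'-t)\qquad(s\le t\le t').
\]
The same holds for backward states with time reversed, and one origin can be
chosen for finitely many processes and states.
\end{lem}

We always take $\theta\ge1/\log L$, and let $\theta$ tend to zero so slowly
that the errors $o(L)$ met earlier are $o(T)$.

\begin{proof}
The first claim follows from \eqref{eq:rate} by a diagonal argument. For the
second, put $\psi(t)=dt-h(X(0,t)\mid Y,S_0)$ for $t\ge0$. Then
$0\le\psi\le h(S_0)$ and
\[
\psi(t')-\psi(t)=d(t'-t)-h\bigl(X(t,t')\mid Y,S_0,X(0,t)\bigr)\ge0 .
\]
For $0\le s\le t$, the pair $(S_0,X(0,t))$ determines $(S_t,X(s,t))$. So the
required identity holds with an error of at most $\psi(t')-\psi(t)$. A
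backward state gives a similar bounded monotone function, measured from the
right end of an interval. Given $j$, a long enough interval therefore contains
a window of length $2j$ on which all these functions vary by less than $1/j$.
Move the origin to the centre of this window, and let $j\to\infty$ slowly.
\end{proof}

The third lemma turns full dimension into small values of $\abs{x_1x_2}$.

\begin{lem}\label{lem:hit}
For each $c_1>0$ there is $c_2>0$ with the following property. Let
$T\to\infty$, let $\Gamma$ be a grid of depth $o(T)$, and let
$0<\varepsilon\le1$ with $\log(1/\varepsilon)=o(T)$. Let $\mu$ be a
probability measure on $[0,1]$ which gives mass at most $e^{-c_1T}$ to every
interval of length $e^{-T/400}$. Then for all $p$ in a fixed neighbourhood of
the identity in $\SL_2(\R)$, apart from a set of Haar measure at most
$e^{-c_2T}$,
\[
\mu\bigl\{y: U(y)p\Gamma\text{ contains some $x$ with }
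2\le x_2\le e^{T/5},\ \abs{x_1x_2}\le\varepsilon\bigr\}\gg\varepsilon .
\]
\end{lem}

\begin{proof}
We first claim that if a grid $\Gamma'$ has depth $\Delta$, and $Re^{-\Delta}$
exceeds a suitable absolute constant, then
\begin{equation}\label{eq:density}
\mathrm{Leb}\bigl\{s\in[0,1]: U(s)\Gamma'\text{ contains some $x$ with }
R\le x_2\le2R,\ \abs{x_1x_2}\le\varepsilon\bigr\}\gg\varepsilon .
\end{equation}
Let $c$ be a small constant. There are $\gg cR^2$ points $x\in\Gamma'$ with
$R\le x_2\le(1+c)R$ whose \emph{slope} $-x_1/x_2$ lies in $[1/4,3/4]$. Suppose
that two of them, $x\ne x'$, have slopes within $R^{-2}$ of each other. Then
$\abs{x\wedge x'}\le4$, and $x'-x$ is a multiple of a primitive lattice vector
$z$ with $\abs z\ll cR$ and $\abs{x\wedge z}\le4$. For fixed $z$, the number
$x\wedge z$ lies in a fixed coset of $\Z$, so $x$ lies on one of at most nine
lines. These lines pass within $4e^\Delta$ of the origin, so each contains
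$\ll cR/\abs z$ of our points. A unimodular lattice has $\ll1+X^2$ primitive
vectors of length at most $X$. Summing over $z$, we find
$\ll cR(cR+e^\Delta)$ such points $x$, which is less than half of the total.
The intervals of radius $\varepsilon/(4R^2)$ about the remaining slopes are
disjoint, and they lie in the set in \eqref{eq:density}. This proves the
claim.

Put $\tau=T/100$ and $R=e^{T/10}$. Let $F$ be the indicator function of the
set of $s\in[-5,5]$ for which $U(s)\Gamma$ contains a point with
$Re^{\tau/2}\le x_2\le2Re^{\tau/2}$ and $\abs{x_1x_2}\le\varepsilon$. Let
$\phi$ be the uniform probability density on $[0,e^{-\tau}]$. Applying
\eqref{eq:density} to the grids $a_\tau U(s_0)\Gamma$ gives
$F*\phi\ge c_0\varepsilon$ on $[-4,4]$, with $c_0$ absolute. Put
\[
G(\alpha,s)=\int(F-F*\phi)(\alpha y+s)\,d\mu(y).
\]
By Plancherel's theorem,
\[
\int_{1/2}^2\int_\R\abs{G}^2\,ds\,d\alpha
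=\int_\R|\hat F(\xi)|^2\,|1-\hat\phi(\xi)|^2
\int_{1/2}^2\abs{\hat\mu(\alpha\xi)}^2d\alpha\,d\xi .
\]
If $\abs\xi\le e^{\tau/2}$, then $|1-\hat\phi(\xi)|\ll e^{-\tau/2}$. Otherwise
the inner integral on the right is
\[
\ll\iint\min\bigl(1,\abs{\xi(y-y')}^{-1}\bigr)\,d\mu(y)\,d\mu(y')
\ll e^{-\tau/4}+e^{-c_1T}.
\]
Since $\varepsilon=e^{-o(T)}$, Chebyshev's inequality shows that
$\int F(\alpha y+s)\,d\mu(y)\ge c_0\varepsilon/2$ for all
$(\alpha,s)\in[1/2,2]\times[-1,1]$ outside a set whose measure is
exponentially small in $T$.

Now $U(y)a_\chi U(s)=a_\chi U(e^{-\chi}y+s)$, and $a_\chi$ preserves
$x_1x_2$. Near the identity, write $p=a_\chi U(s)p^-$ with $p^-$ lower
unipotent. Apply the above to each grid $p^-\Gamma$ and use Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
\emph{Step 1: itineraries.} Let $\varphi_t(x)=g_t(x+b_t)$ and
\[
M(s,t)=\varphi_t^{-1}a_{(t-s)L}\,\varphi_s .
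\]
This is an affine automorphism of $\Z^2$ with linear part $\gamma(s,t)$, and
its coefficients are at most $e^{(t-s)L/2+o(L)}$. Let $v_t$ and $w_t$ be the
columns of $g_t^{-1}$, so that $v_t\wedge w_t=1$ and
$g_tx=(x\wedge w_t,\,v_t\wedge x)$.

Compare two outcomes, marking the second with a prime, and put
$p=\varphi_s'\varphi_s^{-1}$. If they have the same $M(s,s+r)$, then
$a_{rL}\,p\,a_{-rL}=\varphi'_{s+r}\varphi_{s+r}^{-1}$ has coefficients
$e^{o(L)}$. Conversely, this bound leaves $e^{o(L)}$ possibilities for
$M'(s,s+r)M(s,s+r)^{-1}$. Written out, the bound says that
\begin{equation}\label{eq:dict}
\abs{w_s\wedge w_s'}\le e^{-rL+o(L)},\qquad
\abs{(b_s'-b_s)\wedge w_s'}\le e^{-rL/2+o(L)} .
\end{equation}
For $\gamma$, only the first condition appears. Thus $\gamma(s,s+r)$ and the
direction of $w_s$ to precision $e^{-rL}$ determine each other. The same holds
for $\gamma(s-r,s)$ and the direction of $v_s$. It also follows that $\gamma$
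and $M$ are processes, that $\gamma$ has rate at most $1$, and that no value
of $h$ depends on the choice of the $g_t$. Finally,
\begin{equation}\label{eq:state}
v_t=e^{-(t-s)L/2}\gamma(s,t)v_s,\qquad
w_s=e^{-(t-s)L/2}\gamma(s,t)^{-1}w_t ,
\end{equation}
and both of these linear maps have norm at most $e^{o(L)}$.

\smallskip
\emph{Step 2: zooming in.} Let $t_0\in(0,1)$ be regular for $\gamma$ and $M$
given $y$, with rates $d$ and $\tilde d$. Apply Lemma \ref{lem:zoom}. From now
on, times, cubes and $h$ refer to the new scale $T$. By \eqref{eq:state},
$[v_t]_2$ is a forward state and $[w_t]_2$ is a backward state. So we may
assume that for all $r>0$,
\begin{gather}
h\bigl(\gamma(0,r)\mid y,[v_0]_2\bigr)
=h\bigl(\gamma(-r,0)\mid y,[w_0]_2\bigr)=dr,\label{eq:P1}\\
h\bigl(M(-2,2)\mid y,[v_{-2}]_2\bigr)=4\tilde d .\label{eq:P2}
\end{gather}
Let $\tau_0=t_0L+o(L)$ be the new origin. Write $y=y_0+e^{-\tau_0}y'$, where
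$y_0$ is the left endpoint of the dyadic interval containing $y$ whose length
lies in $(e^{-\tau_0}/2,e^{-\tau_0}]$. Write
\[
a_{\tau_0}U(y_0)\Gamma=g(\Z^2+b),
\]
where $g$ and $b$ are functions of $(\Gamma,y_0)$, with $\abs g=e^{o(T)}$ and
$b\in[0,1)^2$. We may take $g_0=U(y')g$ and $b_0=b$. By (ii),
\begin{equation}\label{eq:fresh}
I(\Gamma;y\mid y_0)=o(T),\qquad
h([y']_r\mid y_0)=h([y']_r\mid\Gamma,y_0)=\sigma r .
\end{equation}

\smallskip
\emph{Step 3: three futures.} Let $y_1,y_2,y_3$ be copies of $y$ which are
independent given $(\Gamma,y_0)$. On this larger space we use only Shannon's
inequalities, and we do not apply (F2). Write $h^*$ for $h$ conditioned on all
three copies. Conditional independence gives
$I(\Gamma;y_1,y_2,y_3\mid y_0)\le3I(\Gamma;y\mid y_0)=o(T)$. Hence
\begin{equation}\label{eq:star}
h^*(X)=h(X\mid y)=h(X\mid y_0)
\quad\text{for every function $X$ of $(\Gamma,y_0)$.}
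\end{equation}
By \eqref{eq:fresh} and (F3), the numbers $y_1',y_2',y_3'$ are
$e^{-o(T)}$-separated with probability $1-o(1)$. For the $i$th copy we have
$w_0=g^{-1}(-y_i',1)$. An element of $\SL_2(\R)$ is fixed up to sign by its
action on three directions. So, given the $y_i$ and outside an event of
probability $o(1)$, the three directions of $w_0$ to precision $e^{-rT}$
determine $[g]_r$. By Step 1,
\begin{equation}\label{eq:upper}
h([g_0]_r\mid y)=h^*([g]_r)\le3dr .
\end{equation}
Together with (iii), this gives $d>0$.

\smallskip
\emph{Step 4: the rate is $1$.} Let $0<r\le2$. The cube $[g_0]_r$ carries the
same information as $[v_0]_r$ together with the direction of $w_0$ to
precision $e^{-rT}$. The same is true with $v_0$ and $w_0$ exchanged. By
\eqref{eq:P1} and \eqref{eq:upper},
\[
V(r):=h([v_0]_r\mid y)=h([w_0]_r\mid y)=h([g_0]_r\mid y)-dr\le2dr .
\]
Also $V(r)\ge dr$, because $[v_0]_r$ determines $\gamma(-r,0)$, and
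$h([w_0]_r\mid y,[v_0]_2)\ge dr$ by \eqref{eq:P1}. Apply Lemma \ref{lem:inc}
with $t=d$ and with $s$ tending to $d$ from below. This gives $V(r)=2dr$ for
all $r\le2$. If $d<1$, we may apply the lemma again with $s=d$ and $t=2d$, and
we get $V(1)>2d$. This is a contradiction, so $d=1$, which proves (a). We have
also shown that
\begin{equation}\label{eq:full}
h([g]_2\mid y_0)=6 .
\end{equation}

\smallskip
\emph{Step 5: the shift says nothing about the lattice.} Write
$2\tilde d=2+f$. By Step 1, $([g_0]_2,[b]_1)$ determines $M(-2,2)$. By Step 1
and \eqref{eq:state}, $(\gamma(-2,2),[v_{-2}]_2)$ determines $[g_0]_2$. So
\eqref{eq:P2} gives
\[
h([b]_1\mid y,[g_0]_2)\ge
h\bigl(M(-2,2)\mid y,\gamma(-2,2),[v_{-2}]_2\bigr)\ge4\tilde d-4=2f .
\]
With \eqref{eq:star} and \eqref{eq:full}, this yields
\begin{equation}\label{eq:joint}
h^*([g]_2,[b]_1)\ge6+2f .
\end{equation}
Let $\gamma_i$ and $M_i$ be $\gamma(0,2)$ and $M(0,2)$ for the $i$th copy.
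Then $h^*(\gamma_i)\le2$ and $h^*(M_i)\le2+f$. When the $y_i'$ are separated,
the three $\gamma_i$ determine $[g]_2$, and by \eqref{eq:dict} any two of the
$M_i$ determine $[b]_1$. Submodularity of entropy and \eqref{eq:joint} give
\[
h^*(M_1,[b]_1)\le h^*(M_1,M_2)+h^*(M_1,M_3)-h^*(M_1,M_2,M_3)\le2+2f .
\]
So $h^*(\gamma_i,[b]_1)\le2+2f$ for each $i$, while
$h^*(\gamma_1,\gamma_2,[b]_1)\ge4+2f$ by \eqref{eq:joint}. A second use of
submodularity gives $h^*([b]_1)\le2(2+2f)-(4+2f)=2f$. Comparing this with
\eqref{eq:joint}, we conclude that
\begin{equation}\label{eq:fullb}
h([g]_2\mid y_0,[b]_1)=6 .
\end{equation}

\smallskip
\emph{Step 6: proof of} (b). Our present measure is $\PP(\,\cdot\mid\mathcal E)$
for a large event $\mathcal E$, and we may assume that
$\log(1/\varepsilon)=o(T)$. Let $\mu_{y_0}$ be the law of $y'$ given $y_0$
under this measure. By \eqref{eq:fresh} and (F3), it satisfies the hypothesis
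of Lemma \ref{lem:hit} with $c_1=\sigma/500$, except for $y_0$ in a set of
probability $o(1)$.

Fix such a $y_0$ and a cube $[b]_1$ with corner $b_*$. The possible matrices
$g$ are covered by $e^{o(T)}$ right translates of a small neighbourhood of the
identity, by matrices $g_*$ of norm $e^{o(T)}$. Apply Lemma \ref{lem:hit},
with $\varepsilon/2$, to each grid $g_*(\Z^2+b_*)$. A ball of radius $e^{-2T}$
in $\SL_2(\R)$ has measure $\asymp e^{-6T}$. So for all but
$e^{(6-c_2)T+o(T)}$ cubes $[g]_2$, the matrix $g$ lies within $e^{-2T+o(T)}$
of some $pg_*$ with $p$ not exceptional. Passing from $pg_*(\Z^2+b_*)$ to
$g(\Z^2+b)$ moves the points supplied by the lemma by at most $e^{-T+o(T)}$,
and changes $x_1x_2$ by $o(\varepsilon)$. Undoing $a_{\tau_0}$ keeps $x_2$ in
$[1,e^L]$.

Let $\mathcal H$ be the event in (b). Call $(\Gamma,y_0)$ \emph{good} if
$\mathcal H$ holds for a set of $y'$ of $\mu_{y_0}$-measure $\gg\varepsilon$.
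By \eqref{eq:fullb} and flatness, the exceptional cubes have total probability
$o(1)$. So $(\Gamma,y_0)$ is good with probability $1-o(1)$ given
$\mathcal E$. Discard the values $y_0$ with
$\PP(y_0\mid\mathcal E)<\PP(y_0)/2$. The remaining good pairs have probability
at least $1/3$ given $\mathcal E$, and so they have $\PP$-probability at least
$\PP(\mathcal E)/3$. For such a pair, the law of $y'$ given $(\Gamma,y_0)$
under the product measure $\PP$ is at least $\PP(\mathcal E)\mu_{y_0}/2$.
Hence $\PP(\mathcal H)\gg\varepsilon\,\PP(\mathcal E)^2$.
\end{proof}

We now deduce the main theorem. Part (a) of Theorem \ref{thm:key} is used at a
long scale, to keep our lattices away from the cusp. Part (b) is used at a
very short scale.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $0<\lambda<1$ and $Q_0\ge2$. Consider the set of $\beta\in[0,1)$ for which
there are $\delta$ and $\kappa$ such that \eqref{eq:main} has no solution
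$q\ge Q_0$. The set $E$ is contained in a countable union of integer
translates of such sets, so it suffices to show that each of them has upper
box dimension zero. Suppose that one does not. Then there are $\eta>0$ and a
sequence $K\to\infty$ for which it contains $e^{\eta K}$ points which are
$e^{-K}$-separated. Choose $\beta$ uniformly among these points, and let
$\delta$ and $\kappa$ be corresponding shifts.

\smallskip
\emph{Step 1: digits.} For a real \emph{position} $s\in[0,2K]$, let $n(s)$ be
the largest $n_k\le e^s$. Since $n_k\ge2^k$, the hypothesis on $\D$ gives
$n(s)\ge e^sK^{-O(1)}$. Every scale that we use will be of larger order than
$\log K$, so factors $K^{O(1)}$ do not affect $h$. Let $\kappa(s)\in[0,n(s))$
be the residue of $\kappa$ modulo $n(s)$. For $s\le t$ put
\[
B(s,t)=\lfloor n(t)\beta\rfloor\bmod\frac{n(t)}{n(s)},\qquad
A(s,t)=\Bigl(B(s,t),\ \frac{\kappa(t)-\kappa(s)}{n(s)}\Bigr).
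\]
These are the digits of $\beta$, and of $(\beta,\kappa)$, between the
positions $s$ and $t$.

At scale $K$, both $B$ and $A$ are processes, and $h(B(0,K))\ge\eta$. So there
is a point of $(0,1)$ which is regular for both, and at which $B$ has a
positive rate $\sigma$. Zoom in there by Lemma \ref{lem:zoom}. Call the new
scale $L$, so that $K/\log K\le L=o(K)$, and from now on measure positions
from the new origin. Then
\begin{equation}\label{eq:linear}
h(B(sL,tL))=\sigma(t-s)\qquad(s\le t).
\end{equation}

Let $S(s)$ be the dyadic interval of length $\asymp e^{-4L}$ which contains
the fractional part of $\kappa(s)\beta-\delta$. For $s\le t$ we have
\[
(\kappa(t)-\kappa(s))\beta\equiv
\frac{\kappa(t)-\kappa(s)}{n(s)}\,\{n(s)\beta\}\pmod1 .
\]
So $S(s)$ and $S(t)$ determine each other once $A(s,t+4L)$ is given.
Consequently $(S(t-4L),A(t-4L,t))$ is a forward state for $A$, and
$(S(t),A(t,t+4L))$ is a backward state. Choose the origin as in Lemma
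\ref{lem:zoom}, and put
\[
Z=B(-L,0),\qquad C=\bigl(B(0,4L),S(0)\bigr),\qquad Y=B(4L,5L).
\]
By the lemma, $A(4L,5L)$ has mutual information $o(L)$ with
$(A(-L,4L),S(0))$, and $A(-L,0)$ has mutual information $o(L)$ with
$(A(0,4L),S(0))$. Together with \eqref{eq:linear}, this gives
\begin{equation}\label{eq:ZY}
h(Z\mid C)=h(Y\mid C)=\sigma,\qquad I(Z;Y\mid C)=o(L).
\end{equation}

\smallskip
\emph{Step 2: grids from digits.} For $s\le t$ write $e^\tau=n(t)/n(s)$, and
let $\Delta(s,t)$ be the depth of the lattice
\[
\Lambda(s,t)=a_\tau U\bigl(e^{-\tau}B(s,t)\bigr)\Z^2 .
\]
It differs by $O(1)$ from the depth of $a_\tau U(n(s)\beta)\Z^2$. Increasing
$s$ passes to a rescaled sublattice, so $\Delta(s,t)$ is Lipschitz in both
variables up to an error $O(\log K)$.

Given a scale $\ell\le t-s$ and a constant $\zeta$, consider the pair
\begin{equation}\label{eq:pair}
\Gamma=\Lambda(s,t)+(e^{\tau/2}\zeta,0),\qquad
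y=\frac{n(t)}{n(t+3\ell)}\,B(t,t+3\ell).
\end{equation}
Then $U(y)\Gamma=a_\tau\bigl(U(\xi)\Z^2+(\zeta,0)\bigr)$, where $\xi$ is
$\{n(s)\beta\}$ truncated at position $t+3\ell$. Let $0\le r\le1$ and
$n=n(s+r\ell)/n(s)$. Suppose that two outcomes have the same
$B(s+r\ell,t+3\ell)$ but different $B(s,s+r\ell)$. Then $\xi'-\xi$ lies in
$n^{-1}\Z\setminus\Z$. If $g$ and $g'$ are bases of the two lattices at any
common time, then $g^{-1}g'$ has entries in $n^{-1}\Z$ and is not integral. So
it is at distance at least $1/n$ from the identity. Hence, at scale $\ell$ and
under condition (i) of Section \ref{sec:grids},
\begin{equation}\label{eq:sep}
h([g_{t'}]_r\mid y)\ge h\bigl(B(s,s+r\ell)\mid B(s+r\ell,t+3\ell)\bigr)
\qquad(0\le t'\le1).
\end{equation}

\smallskip
\emph{Step 3: there are no long excursions.} Fix $c>0$, and suppose that
$\Delta(s,t)>cL$ for some $-L\le s\le t\le5L$. Then
$\abs{n(s)\beta-p/q}\ll q^{-2}e^{-2cL}$ for some fraction $p/q$ with
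$q\le e^{4L}$. Fix $n(s)$ and the dyadic range $Q\le q<2Q$, which can be done
in $O(L^2)$ ways, and put $s'=s+2\log Q$. Given $B(s,s')$, there are
$K^{O(1)}$ choices for $p/q$ modulo $1$, and hence for $B(s,s'+2cL)$. By
\eqref{eq:linear} and flatness, the probability of our supposition is at most
$e^{-2c\sigma L+o(L)}$. After conditioning on an event of probability
$1-o(1)$, we may therefore assume that
\begin{equation}\label{eq:macro}
\Delta(s,t)=o(L)\qquad(-L\le s\le t\le5L).
\end{equation}

\smallskip
\emph{Step 4: short excursions are rare.} Let $D=(\log K)^{5/4}$, and let
$(s,t)$ be uniformly distributed on $[-L,0]\times[4L,5L]$, independently of
$\beta$. We claim that
\begin{equation}\label{eq:micro}
\Delta(s,t)\le D\quad\text{with probability }1-o(1).
\end{equation}
If not, there are $c>0$, a position $s$, and an event of probability at least
$c$ on which $\Delta(s,t)>D$ for a proportion at least $2c$ of
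$t\in[4L,5L]$. Condition on this event. Form the pair \eqref{eq:pair} with
this $s$ and with $t=4L$, $\ell=L$ and $\zeta=0$. It is admissible by
\eqref{eq:linear}, \eqref{eq:sep} and \eqref{eq:macro}.

Divide $[0,1]$ into $J$ equal intervals. After conditioning on an event of
probability at least $2^{-J}$, there are at least $cJ$ fixed intervals in each
of which $\Delta(\Gamma_{t'})>D/2$ for a proportion at least $c$ of the times
$t'$. Let $[t_1,t_2]$ be one of them, and put $T=L/J$. We count the possible
values of $\gamma(t_1,t_2)$.

After a signed permutation of its columns, we have
$g_{t_1}=p^-a_\chi U(\vartheta)$, where $\abs\vartheta\le1$, $\chi=o(L)$, and
$p^-$ is lower unipotent of norm $e^{o(L)}$. So, apart from an initial time
$o(L)$ and a time shift $o(L)$, the orbit stays a bounded distance from
$(a_xU(\vartheta)\Z^2)_{0\le x\le T}$. A partial quotient $b$ of $\vartheta$
causes an excursion of depth $\frac12\log b+O(1)$ and duration $2\log b+O(1)$,
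and there are no other excursions. The final depth is $o(L)$, so $\vartheta$
has a convergent with denominator $e^{T/2+o(L)}$. Modulo $1$, this convergent
determines $\gamma(t_1,t_2)$, by \eqref{eq:dict}. For each fixed $b_0$, those
of its partial quotients which exceed $b_0$ have product at least $e^{cT/3}$.

Let $q(\mathbf b)$ be the denominator of the continued fraction with partial
quotients $\mathbf b=(b_1,\dots,b_j)$. Put $z=1+c/12$ and
$\Sigma=\sum_{\mathbf b}q(\mathbf b)^{-2z}<\infty$, where the empty word is
included. Denominators are supermultiplicative under concatenation. Splitting
each word at its large entries, we get
\[
\sum_{\mathbf b}q(\mathbf b)^{-2z}\prod_{b_i>b_0}b_i^{1/2}
\le\sum_{j\ge0}\Sigma^{j+1}\Bigl(\sum_{b>b_0}b^{1/2-2z}\Bigr)^j<\infty
\]
when $b_0$ is large. So there are at most $e^{zT-cT/6+o(L)}$ such convergents,
and
\[
h(\gamma(t_1,t_2))\le(1-c/12)/J .
\]
On the other intervals we have the bound $1/J$. The sum of $h(\gamma\mid y)$
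over the partition is therefore at most $1-c^2/12$. By (F1), this sum was the
same before the last conditioning. Letting $J\to\infty$ contradicts Theorem
\ref{thm:key}(a), and \eqref{eq:micro} follows. We return to the measure
reached at the end of Step 3.

\smallskip
\emph{Step 5: two almost independent blocks.} Put $m=(\log K)^{3/2}$ and
$N=\lfloor L/m\rfloor$. For $1\le i,j\le N$ let
\[
Z_i=B\bigl(-im,-(i-1)m\bigr),\qquad Y_j=B\bigl(4L+(j-1)m,\,4L+jm\bigr),
\]
and let $C_{ij}=(C,Z_{<i},Y_{<j})$. This consists of $S(0)$ and the digits of
$\beta$ between $Z_i$ and $Y_j$. Choose $i$ and $j$ uniformly at random. By
the chain rule,
\[
\sum_{i=1}^NI(Z_i;Y_j\mid C_{ij})=I(Z_{\le N};Y_j\mid C,Y_{<j})
\le H(Y_j)\ll m .
\]
So the average of $I(Z_i;Y_j\mid C_{ij})$ is $\ll m^2/L=K^{-1+o(1)}$.

We also need both blocks to carry information. Write $\iota(X\mid X')$ for
minus the logarithm of the conditional probability of the observed value of
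$X$ given that of $X'$. By \eqref{eq:ZY} and (F3),
\[
\sum_{j=1}^N\iota(Y_j\mid C,Y_{<j})\ge\sigma L-o(L)
\]
with probability $1-o(1)$. Each $Y_j$ takes at most $e^{m+o(m)}$ values, so
the amount by which a term exceeds $m$ has mean $o(m)$. Hence, with
probability $1-o(1)$, at least $\sigma N/3$ of the terms exceed $\sigma m/2$.
The same is true of the numbers $\iota(Z_i\mid C,Z_{<i})$.

Next, the difference $\iota(Y_j\mid C,Y_{<j})-\iota(Y_j\mid C_{ij})$ is a
log-likelihood ratio. Its negative part has mean at most $1$, and its mean is
$I(Y_j;Z_{<i}\mid C,Y_{<j})$. The sum of these means over $j$ is $o(L)$ by
\eqref{eq:ZY}. So the difference is $o(m)$ with probability $1-o(1)$, and the
same holds for $Z_i$. Combining this with \eqref{eq:micro} and the Lipschitz
property of $\Delta$, we see that with probability at least $\sigma^2/10$,
\begin{equation}\label{eq:good}
\begin{gathered}
\iota(Z_i\mid C_{ij})\ge\sigma m/3,\qquad\iota(Y_j\mid C_{ij})\ge\sigma m/3,\\
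\Delta(s,t)=o(m)\quad\text{for all positions $s$ in $Z_i$ and $t$ in $Y_j$.}
\end{gathered}
\end{equation}

By Markov's inequality we can fix $i$, $j$ and a value of $C_{ij}$ so that,
under the conditional law $\PP'$ of $(Z_i,Y_j)$, the event \eqref{eq:good} has
probability $\gg1$ and $I(Z_i;Y_j)\le K^{-1+o(1)}$. Let $\PP$ be the product
of the two marginals of $\PP'$, and let $\mathcal F$ be the set of pairs which
have $\PP'$-probability zero. The mutual information is the relative entropy
of $\PP'$ with respect to $\PP$, and by Jensen's inequality this is at least
$-\log(1-\PP(\mathcal F))$. Therefore
\begin{equation}\label{eq:forbidden}
\PP(\mathcal F)\le K^{-1+o(1)} .
\end{equation}
By Pinsker's inequality, \eqref{eq:good} also has $\PP$-probability $\gg1$.

\smallskip
\emph{Step 6: the contradiction.} Work at scale $m$. Condition $\PP$ on
\eqref{eq:good}, and apply (F2) to the sub-blocks of $Z_i$ and $Y_j$. This
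gives a measure $\PP(\,\cdot\mid\mathcal E)$ with $\mathcal E$ large. Under
it, $h(Z_i)$ and $h(Y_j)$ are at least $\sigma/3$, and
$I(Z_i;Y_j)\le-\log\PP(\mathcal E)\le m^{1/2+o(1)}$.

Read $Z_i$ downwards and $Y_j$ upwards. The value of $h$ on the first $rm$
positions of either block is a Lipschitz function of $r\in[0,1]$. So these two
functions have positive derivatives $\sigma_1$ and $\sigma_2$ at some points
$r_1,r_2\in(0,1)$. Let $s_1$ and $t$ be the corresponding positions, and put
$W=B(s_1,t)$. Pass to the scale $\ell=\theta m$, where $\theta\to0$ slowly and
$\theta\ge1/\log m$, so that $\ell/\log K\to\infty$. At this scale,
\begin{equation}\label{eq:last}
h\bigl(B(s_1-r\ell,s_1),\,B(t,t+r'\ell)\mid W\bigr)=\sigma_1r+\sigma_2r'
\qquad(r,r'\ge0).
\end{equation}
By (F3) and Markov's inequality, we can fix a value of $W$ for which these
blocks remain flat with the entropies \eqref{eq:last}, and for which
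\[
\PP(\mathcal E\mid W)\gg\PP(\mathcal E),\qquad
\PP(\mathcal F\mid W)\ll\PP(\mathcal F)/\PP(\mathcal E).
\]
Since $m^{1/2+o(1)}=o(\log K)$, it follows from \eqref{eq:forbidden} that
\begin{equation}\label{eq:forbW}
\PP(\mathcal F\mid W)\le K^{-1+o(1)} .
\end{equation}

Let $s=s_1-\ell$, let $\zeta$ be the left endpoint of $S(0)$, and form the
pair \eqref{eq:pair}. Under $\PP(\,\cdot\mid W)$, the grid $\Gamma$ and the
point $y$ are independent. Conditioned on $\mathcal E$, the pair is
admissible, by \eqref{eq:good}, \eqref{eq:last} and \eqref{eq:sep}. Apply
Theorem \ref{thm:key}(b) with $\varepsilon=K^{-\lambda}/10$. With
$\PP(\,\cdot\mid W)$-probability at least $K^{-\lambda-o(1)}$, there is an
integer $q$ such that
\begin{equation}\label{eq:sol}
e^{\tau/2}\le q\le e^{\tau/2+\ell},\qquad
q\norm{q\xi+\zeta}\le\varepsilon .
\end{equation}
Here $\xi$ is as in Step 2, and $4L-o(L)\le\tau\le6L+o(L)$.

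We claim that every pair $(Z_i,Y_j)$ satisfying \eqref{eq:sol} lies in
$\mathcal F$. Otherwise these digits, together with our fixed value of
$C_{ij}$, belong to one of the original triples $(\beta,\delta,\kappa)$. For
this triple,
\[
\abs{\{n(s)\beta\}-\xi}\le e^{-\tau-3\ell}K^{O(1)},\qquad
\norm{\kappa(0)\beta-\delta-\zeta}\ll e^{-4L}.
\]
So the integer $Q=n(s)q+\kappa(0)$ satisfies
$q\norm{Q\beta-\delta}\le2\varepsilon$. Also $Q\equiv\kappa\bmod n(s)$, so
\[
Q\abs{Q-\kappa}_\D\le q+n(0)/n(s)\le2q .
\]
Our origin is at $(t_0+o(1))K$ for some $t_0\in(0,1)$, so $Q_0\le Q\le e^K$.
Thus
\[
Q\abs{Q-\kappa}_\D\norm{Q\beta-\delta}\le4\varepsilon<(\log Q)^{-\lambda},
\]
contrary to the choice of $\delta$ and $\kappa$. This proves the claim.

Hence $\PP(\mathcal F\mid W)\ge K^{-\lambda-o(1)}$. Since $\lambda<1$, this
contradicts \eqref{eq:forbW}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

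Theorem \ref{thm:main} does not settle \eqref{eq:mixed} for every $\beta$. The
argument starts from positive entropy and says nothing about a given number.
With shifts allowed, some exceptional set is unavoidable, since it must
contain the rationals.

The exponent $1$ comes from the bound $m^2/L$ for the mutual information in
Step 5 of the last proof. We lose a factor $K^{o(1)}$ there and in Theorem
\ref{thm:key}(b), so the proof does not reach the endpoint. It would be
interesting to know whether
$\liminf q\log q\,\abs{q-\kappa}_\D\norm{q\beta-\delta}$ is finite for all
shifts, for every $\beta$ outside a set of dimension zero.

The hypothesis on $\D$ is what allows us to cut the expansion of $\beta$ into
blocks only slightly longer than $\log K$. It neither implies nor follows from
the condition $n_k\le C^k$ of \cite{HJK}, which permits occasional very large
ratios. We have not determined the dimension of the exceptional set for such
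sequences.

\begin{thebibliography}{99}

\bibitem{AGVY} M. Aka, A. Gorodnik, P. Vishe and Y. Yifrach, \emph{The fully
inhomogeneous $p$-adic Littlewood conjecture}, arXiv:2609.26137.

\bibitem{AT} L. Ambrosio and P. Tilli, \emph{Topics on analysis in metric
spaces}, Oxford University Press, 2004.

\bibitem{BV} D. Badziahin and S. Velani, \emph{Multiplicatively badly
approximable numbers and generalised Cantor sets}, Adv. Math. \textbf{228}
(2011), 2766--2796.

\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective
equidistribution for random walks on some homogeneous spaces},
arXiv:2409.03300.

\bibitem{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for
self-similar measures}, arXiv:2409.08061.

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes,
\emph{Stationary measures and equidistribution for orbits of nonabelian
semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

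\bibitem{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh,
\emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam.
Systems \textbf{29} (2009), 1705--1722.

\bibitem{CJ} S. Chow and O. Jones, \emph{A note on the $p$-adic inhomogeneous
Littlewood conjecture}, arXiv:2610.15809.

\bibitem{CT} S. Chow and N. Technau, \emph{Dispersion and Littlewood's
conjecture}, arXiv:2307.14871.

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant
measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math.
(2) \textbf{164} (2006), 513--560.

\bibitem{EK} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and
$p$-adic Littlewood-type problems}, Compos. Math. \textbf{143} (2007),
689--702.

\bibitem{HSSZ} M. Hauke, A. Shubin, E. Stefanescu and A. Zafeiropoulos,
\emph{Circle coverings driven by arithmetic sequences: a percolation approach
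to Diophantine approximation and fractal intersections}, arXiv:2604.02005.

\bibitem{HJK} A. Haynes, J. L. Jensen and S. Kristensen, \emph{Metrical
musings on Littlewood and friends}, Proc. Amer. Math. Soc. \textbf{142}
(2014), 457--466.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal
measures}, Invent. Math. \textbf{202} (2015), 427--479.

\bibitem{Host} B. Host, \emph{Nombres normaux, entropie, translations}, Israel
J. Math. \textbf{91} (1995), 419--428.

\bibitem{Kir} B. Kirchheim, \emph{Rectifiable metric spaces: local structure
and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121}
(1994), 113--123.

\bibitem{dMT} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens
simultan\'es}, Monatsh. Math. \textbf{143} (2004), 229--245.

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{On the Hausdorff dimension of
Furstenberg sets and orthogonal projections in the plane}, Duke Math. J.
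\textbf{172} (2023), 3559--3632.

\bibitem{Sha} U. Shapira, \emph{A solution to a problem of Cassels and
Diophantine properties of cubic numbers}, Ann. of Math. (2) \textbf{173}
(2011), 543--557.

\bibitem{St} E. Stefanescu, \emph{The dispersion of dilated lacunary
sequences, with applications in multiplicative Diophantine approximation},
arXiv:2406.19802.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{TZ} N. Technau and A. Zafeiropoulos, \emph{The discrepancy of
$(n_kx)_{k=1}^\infty$ with respect to certain probability measures},
arXiv:1812.06293.

\end{thebibliography}

\end{document}
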